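\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Hyperbolic groups of large CAT($-1$) dimension]{Hyperbolic groups of CAT(0) dimension two\\ and arbitrarily large CAT($-1$) dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the $\CAT(-1)$ dimension of a torsion-free hyperbolic group is not bounded by any function of its $\CAT(0)$ dimension. For every $n$, we construct a hyperbolic double of a free group which acts geometrically on a $\CAT(0)$ square complex but on no $\CAT(-1)$ space of dimension at most $n$.
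\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Since hyperbolic groups were introduced by M. Gromov \cite{Gr}, a basic problem has been to decide to what extent their coarse negative curvature comes from a local one. A group that acts geometrically (properly and cocompactly by isometries) on a $\CAT(-1)$ space is both hyperbolic and $\CAT(0)$. According to the recent preprint \cite{OAI}, some hyperbolic groups are not $\CAT(0)$. There remains the second half of the problem: given a $\CAT(0)$ model of a hyperbolic group, can one find a $\CAT(-1)$ model, and at what cost in dimension?

The \emph{$\CAT(\kappa)$ dimension} of a group is the least dimension of a $\CAT(\kappa)$ space on which it acts geometrically, and is infinite if there is no such space. N. Brady and J. Crisp asked whether the $\CAT(0)$ and $\CAT(-1)$ dimensions of a torsion-free hyperbolic group can differ \cite[Question 4]{BC1}. They later showed that they can.

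\begin{theo}[Brady--Crisp \cite{BC2}]\label{BC}
There is a hyperbolic free-by-cyclic group of $\CAT(0)$ dimension $2$ and $\CAT(-1)$ dimension $3$.
\end{theo}

To our knowledge no larger gap was known, and it was conceivable that one extra dimension always suffices. The following remarks explain why a larger gap calls for a different argument.
\begin{enumerate}[(i)]
\item Gaps between other notions of dimension have been amplified by taking direct products (see \cite{Bri,KO}). This operation destroys hyperbolicity.
\item The proof of Theorem \ref{BC} rests on a classification of the two-dimensional $\CAT(0)$ actions of a two-dimensional group. It does not constrain actions in higher dimension.
\item An obstruction has to distinguish zero curvature from negative curvature, and it has to use more than properness. Indeed, if $\Gamma$ acts properly on a $\CAT(0)$ complex $X$, then it acts properly, with parabolic elements, on the warped product $\R\times_{e^t}X$. This space is $\CAT(-1)$ by \cite{AB}.
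\end{enumerate}

\subsection{The gap is unbounded}
An isometric action is \emph{purely hyperbolic} if every non-trivial element translates some geodesic line by a positive amount. For a torsion-free group, every proper action by semisimple isometries on a complete $\CAT(0)$ space is purely hyperbolic. This includes every geometric action \cite[II.6.10]{BH}. A \emph{flat triangle} is a subset isometric to a non-degenerate solid Euclidean triangle. Our main result is the following.

\begin{theo}\label{main}
For every $n\geq1$ there are a finitely generated free group $F$ and a finitely generated malnormal subgroup $Q<F$ such that the double $\Gamma=F*_QF$ has the following properties.
\begin{enumerate}[(i)]
\item The group $\Gamma$ is torsion-free and hyperbolic. It is the fundamental group of a compact non-positively curved square complex.
\item There is no purely hyperbolic action of $\Gamma$ on a complete $\CAT(-1)$ space of dimension at most $n$.
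\item Every proper $\CAT(0)$ space of dimension at most $n$ on which $\Gamma$ acts geometrically contains a flat triangle.
\end{enumerate}
\end{theo}

\begin{cor}\label{gap}
For every $n$ there is a torsion-free hyperbolic group of $\CAT(0)$ dimension $2$ and $\CAT(-1)$ dimension greater than $n$.
\end{cor}

In (ii) the space need not be a complex or locally compact, and the action need not be discrete. The result contrasts with a theorem of S. Brown \cite{Bro}, by which hyperbolic graphs of free groups with \emph{cyclic} edge groups act geometrically on $\CAT(-1)$ complexes of dimension two.

Corollary \ref{gap} rules out every procedure that turns $\CAT(0)$ models of hyperbolic groups into $\CAT(-1)$ models of controlled dimension. It is a lower bound only, and it does not decide whether every hyperbolic $\CAT(0)$ group is $\CAT(-1)$ in some dimension.

\subsection{Central points}
An action of $F*_QF$ on $Y$ gives an action of $F$ on $Y\times Y$, and the diagonal is a convex subset invariant under $Q$. We choose $Q$ so that this convex subset must contain part of an orbit of $F$ that is not contained in an orbit of $Q$. A non-trivial element of the double then has a fixed point.

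The orbit comes from the topological central point theorem of R. Karasev \cite{Ka}, which we apply to a simplex of energy minimizers modelled on the barycentric simplices of B. Kleiner \cite{Kl}. The resulting point cannot be moved closer to most of its neighbours at once. Helly's theorem shows that a random sample of neighbours, of bounded size, already holds it in place. This is the sampling principle of \cite{Cl,FW}. The Stallings graph of $Q$ is made of random pieces, so numerous that for every action one of them has a good sample at each vertex. We conclude with a maximum principle on that piece, as in the uniqueness theorem for harmonic maps \cite{Ha}.

\part{Geometry}

\section{Preliminaries}
\subsection{\texorpdfstring{$\CAT(0)$ spaces}{CAT(0) spaces}}
Our general reference is \cite{BH}. If $(y_s)_{s\in[0,1]}$ is a geodesic of constant speed in a $\CAT(0)$ space and $x$ is a point, then
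\begin{equation}\label{CN}
d(x,y_s)^2\leq(1-s)\,d(x,y_0)^2+s\,d(x,y_1)^2-s(1-s)\,d(y_0,y_1)^2.
\end{equation}
If equality holds for some $s\in(0,1)$, then the convex hull of $x,y_0,y_1$ is isometric to that of a Euclidean comparison triangle \cite[II.2.9, II.2.10]{BH}. The next lemma is classical (see \cite{BN}). We include the proof for the sake of the equality case.

\begin{lem}\label{quad}
Any four points of a $\CAT(0)$ space $Y$ satisfy
\begin{equation}\label{Q}
d(x,y')^2+d(y,x')^2\leq d(x,y)^2+d(x',y')^2+d(x,x')^2+d(y,y')^2.
\end{equation}
Suppose that equality holds, that $Y$ has no flat triangle and that $\delta=d(x,y)>0$. Then there are $\tau\in\R$ and a unit speed geodesic segment $\gamma$ such that
\[\gamma(0)=x,\qquad\gamma(\delta)=y,\qquad\gamma(\tau)=x',\qquad\gamma(\tau+\delta)=y'.\]
\end{lem}
\begin{proof}
Let $m$ be the midpoint of $[y,x']$. We have $d(x,y')^2\leq2d(x,m)^2+2d(y',m)^2$, and \eqref{Q} follows by applying \eqref{CN} to both terms.

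In case of equality, $m$ is also the midpoint of $[x,y']$ and both instances of \eqref{CN} are equalities. The same holds with the two diagonals exchanged. Hence, at each vertex of the quadrilateral $x,y,y',x'$, the squares of the two adjacent sides add up to half the sum of the squares of the diagonals. So opposite sides are equal, and the six distances are those of a Euclidean parallelogram. Since $Y$ has no flat triangle, equality in \eqref{CN} forces this parallelogram to be degenerate. The four points are therefore isometric to $0,\delta,\tau,\tau+\delta\in\R$ for some $\tau$, and they lie on the geodesic between the two extreme ones.
\end{proof}

To treat parts (ii) and (iii) of Theorem \ref{main} together, we use the following terminology.

\begin{df}
A space is \emph{admissible} if it is either a complete $\CAT(-1)$ space, or a proper Gromov hyperbolic $\CAT(0)$ space without flat triangles.
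\end{df}

An admissible space $Y$ is complete, $\CAT(0)$ and Gromov hyperbolic. For a non-principal ultrafilter $\omega$ on $\mathbb N$, let $Y^\omega$ be the ultrapower formed from bounded sequences in $Y$. It is $\CAT(-1)$ if $Y$ is \cite[II.3.10]{BH}, and it equals $Y$ if $Y$ is proper. Thus $Y$ and $Y^\omega$ are $\CAT(0)$ spaces without flat triangles. A purely hyperbolic action on $Y$ extends to a purely hyperbolic, hence free, action on $Y^\omega$.

\subsection{Dimension}
By the dimension of a $\CAT(0)$ space we mean the supremum of the covering dimensions of its compact subsets. It equals the geometric dimension \cite[Theorem A]{Kl}, and it does not exceed the covering dimension. The product inequality for compact metric spaces gives $\dim(Y\times Y)\leq2\dim Y$. We use finite dimensionality only through the two results below.

\begin{theo}[Theorem 1.1 in \cite{Ka}]\label{karasev}
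Let $\Delta$ be a simplex with $N=(D+1)(r-1)+1$ vertices and let $h$ be a continuous map from $\Delta$ to a metric space of covering dimension at most $D$. Then the images of all the faces of $\Delta$ with $N-(r-1)$ vertices have a common point.
\end{theo}

\begin{theo}[Theorem 1.1 in \cite{Iv}]\label{helly}
Consider finitely many convex subsets of a $\CAT(0)$ space of dimension at most $D$. If any $D+1$ or fewer of them have a common point, then they all have a common point.
\end{theo}

\section{Energy for free groups of rank two}
Let $F_2$ be the free group on $a,b$. Throughout the paper, $W$ is the ball of radius $4$ about the identity in $F_2$. It is symmetric and has $161$ elements.

\subsection{A strict quadrilateral inequality}
In a singular space, a tree for instance, equality in \eqref{Q} may hold for many quadrilaterals with a common side. We show that it cannot hold for a family indexed by $W$.

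\begin{prop}\label{strict}
Let $\rho,\rho'$ be isometric actions of $F_2$ on a $\CAT(0)$ space $Y$ without flat triangles, with $\rho$ free. Let $x,y\in Y$ and set $x_w=\rho(w)x$ and $y_w=\rho'(w)y$. Assume that $\delta=d(x,y)>0$ and that $d(x_w,y_w)\leq\delta$ for all $w\in W$. Then
\[\sum_{w\in W}\left(d(x,y_w)^2+d(y,x_w)^2\right)<\sum_{w\in W}\left(d(x,x_w)^2+d(y,y_w)^2+2\delta^2\right).\]
\end{prop}
\begin{proof}
By \eqref{Q}, the weak inequality holds term by term. Suppose that all terms are equalities. Lemma \ref{quad} gives geodesics $\gamma_w$ and numbers $\tau_w$ such that $\gamma_w$ passes through $x,y,x_w,y_w$ at times $0,\delta,\tau_w,\tau_w+\delta$. In particular $d(x,x_w)=d(y,y_w)$ for all $w\in W$.

Let $v,w$ have length at most $2$. Since $v^{-1}w\in W$, we get $d(x_v,x_w)=d(y_v,y_w)$. We claim that
\begin{equation}\label{line}
d(x_v,x_w)=|\tau_v-\tau_w|.
\end{equation}
We may assume that $\tau_v\leq\tau_w$. Suppose first that $\tau_v\leq0\leq\tau_w$. The geodesics $\gamma_v|_{[\tau_v,\delta]}$ and $\gamma_w|_{[0,\tau_w+\delta]}$ agree on $[0,\delta]$. Their union is a local geodesic, hence a geodesic, and \eqref{line} follows.

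Suppose next that $0\leq\tau_v\leq\tau_w$. The function
\[f(s)=d\big(\gamma_v(\tau_v+s),\gamma_w(\tau_w+s)\big),\qquad s\in[-\tau_v,\delta],\]
is convex. Comparing distances to $x$ shows that $f\geq\tau_w-\tau_v$, with equality at $s=-\tau_v$. Moreover $f(0)=d(x_v,x_w)=d(y_v,y_w)=f(\delta)$. As $-\tau_v\leq0<\delta$, convexity gives $f(0)\leq f(-\tau_v)$, which proves \eqref{line}. The case $\tau_v\leq\tau_w\leq0$ reduces to this one by exchanging the roles of $x$ and $y$ and reversing the geodesics.

Set $\ell_a=d(x,x_a)$ and $\ell_b=d(x,x_b)$. We have $\tau_1=0$, and \eqref{line} shows that $\tau$ changes by $\pm\ell_a$ or $\pm\ell_b$ along each edge of the ball of radius $2$ in the Cayley graph. On this ball, $\tau$ therefore takes its values in
\[\{i\ell_a+j\ell_b\ :\ i,j\in\Z,\ |i|+|j|\leq2\}.\]
This set has at most $13$ elements and the ball has $17$. By \eqref{line} there are $v\neq w$ with $x_v=x_w$. This contradicts the freeness of $\rho$.
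\end{proof}

\subsection{Convexity and coercivity}
For an isometric action of $F_2$ on a $\CAT(0)$ space, we define the \emph{energy}
\[E(y)=\sum_{w\in W}d(y,wy)^2.\]
It is continuous and convex.

\begin{lem}\label{convex}
If the action is free and the space has no flat triangle, then $E$ is strictly convex.
\end{lem}
\begin{proof}
Let $m$ be the midpoint of two points $x,y$ at distance $\delta>0$. Applying \eqref{CN} in each variable gives
\[4\,d(m,wm)^2\leq d(x,wx)^2+d(y,wy)^2+d(x,wy)^2+d(y,wx)^2-2\delta^2.\]
We sum over $W$ and use Proposition \ref{strict} with $\rho=\rho'$. This yields $4E(m)<2E(x)+2E(y)$.
\end{proof}

\begin{lem}\label{coercive}
If the action is purely hyperbolic and the space is admissible, then the sublevel sets of $E$ are bounded.
\end{lem}
\begin{proof}
Let $A$ be an axis of $a$. By Gromov hyperbolicity there are $k\geq1$ and $C$ such that
\[k\,d(y,ay)\geq d(y,a^ky)\geq2d(y,A)-C\]
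for all $y$. So a sublevel set of $E$ lies in a bounded neighbourhood of $A$, and likewise of an axis of $b$. If it is unbounded, these axes have a common endpoint $\xi$. The commutator $[a,b]$ then fixes $\xi$ and preserves the Busemann functions of $\xi$. On the other hand, $[a,b]$ has an axis, and the endpoints of that axis are its only fixed points at infinity. Hence it shifts these Busemann functions by a non-zero constant, a contradiction.
\end{proof}

\section{Central points}\label{central}
From now on we fix $n\geq1$ and set $D=2n$. The letter $N$ denotes an integer of the form $(D+1)(r-1)+1$, and $[N]=\{1,\dots,N\}$. Note that $r\geq N/(D+1)$.

In this section $F$ is a free group whose basis contains the $2N$ letters $a_p,b_p$ for $p\in[N]$. For $w\in F_2$, we write $w_p\in F$ for the image of $w$ under $a\mapsto a_p$, $b\mapsto b_p$. We are given two purely hyperbolic actions of $F$ on an admissible space $Y$ of dimension at most $n$. They define an action of $F$ on the $\CAT(0)$ space $Z=Y\times Y$, which has dimension at most $D$.

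\subsection{A simplex of minimizers}
Let $\Delta$ be the simplex of probability measures on $[N]$. For $p\in[N]$ and $\mu\in\Delta$, we set
\[E_p(z)=\sum_{w\in W}d(z,w_pz)^2,\qquad E_\mu=\sum_p\mu(p)E_p.\]

\begin{lem}\label{continuous}
Each $E_\mu$ has a unique minimizer $h(\mu)$ in $Z$, and the map $h\colon\Delta\to Z$ is continuous.
\end{lem}
\begin{proof}
Each $E_p$ is the sum of two energies, one on each factor. By Lemmas \ref{convex} and \ref{coercive}, $E_\mu$ is strictly convex and has bounded sublevel sets. In a complete $\CAT(0)$ space, a nested family of non-empty bounded closed convex sets has a common point \cite[Theorem 14]{Mo}. So $h(\mu)$ exists and is unique.

Let $\mu_k\to\mu$. For each $k$ some $p$ has $\mu_k(p)\geq1/N$, and then $E_p(h(\mu_k))\leq N\max_qE_q(h(\mu))$. Thus the sequence $(h(\mu_k))$ is bounded. For a non-principal ultrafilter $\omega$, it defines a point $z^\omega$ of $Z^\omega=Y^\omega\times Y^\omega$, and
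\[E_\mu(z^\omega)=\lim_\omega E_{\mu_k}(h(\mu_k))\leq\lim_\omega E_{\mu_k}(h(\mu))=E_\mu(h(\mu)).\]
The infimum of $E_\mu$ on $Z^\omega$ equals its infimum on $Z$, and Lemma \ref{convex} also applies to $Y^\omega$. Hence $z^\omega=h(\mu)$. Since this holds for every $\omega$, we have $h(\mu_k)\to h(\mu)$.
\end{proof}

The compact set $h(\Delta)$ has covering dimension at most $D$. We fix a point $z\in Z$ given by Theorem \ref{karasev} and call it the \emph{central point}. For $p\in[N]$ we define
\begin{equation}\label{phi}
\varphi_p(z')=\sum_{w\in W}\left(d(z',w_pz)^2-d(z,w_pz)^2\right),\qquad z'\in Z.
\end{equation}
Then $\varphi_p(z)=0$. By \eqref{CN}, along every geodesic $(z_s)_{s\in[0,1]}$ we have
\begin{equation}\label{strong}
\varphi_p(z_s)\leq(1-s)\varphi_p(z_0)+s\,\varphi_p(z_1)-s(1-s)\,|W|\,d(z_0,z_1)^2.
\end{equation}

\begin{prop}\label{deep}
For every $z'\in Z$ there are at least $r$ indices $p$ such that $\varphi_p(z')\geq0$.
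\end{prop}
\begin{proof}
Suppose that there are at most $r-1$ such indices. By the choice of $z$, we have $z=h(\mu)$ for some $\mu$ that vanishes on all of them. Thus $\sum_p\mu(p)\varphi_p(z')<0$.

Let $(z_s)$ be the geodesic from $z$ to $z'$. Inequality \eqref{Q} gives
\[d(z,w_pz)^2+d(z_s,w_pz_s)^2\leq2\,d(z,z_s)^2+d(z_s,w_p^{-1}z)^2+d(z_s,w_pz)^2.\]
Summing over the symmetric set $W$, we obtain
\[E_p(z_s)-E_p(z)\leq2\varphi_p(z_s)+2|W|\,d(z,z_s)^2\leq2s\,\varphi_p(z')+2s^2|W|\,d(z,z')^2.\]
Hence $E_\mu(z_s)<E_\mu(z)$ for small $s>0$, which contradicts $z=h(\mu)$.
\end{proof}

\subsection{Rules and nets}
We now record what we need about the two actions in a finite object.

\begin{df}
A \emph{rule} on $[N]$ is a map $V$ that assigns to every non-empty $B\subseteq[N]$ with $|B|\leq D+1$ a subset $V(B)\subseteq[N]$ with $|V(B)|\geq N/(D+1)$. A non-empty set $R\subseteq[N]$ is a \emph{net} for $V$ if $R\cap V(B)\neq\emptyset$ for every non-empty $B\subseteq R$ with $|B|\leq D+1$.
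\end{df}

There are at most $N^{D+1}$ such sets $B$, so there are at most $2^{N^{D+2}}$ rules.

\begin{prop}\label{rule}
There is a rule $V$ on $[N]$ with the following property. If $R$ is a net for $V$, then no point of $Z$ satisfies $\varphi_p<0$ for all $p\in R$.
\end{prop}
\begin{proof}
For non-empty $B\subseteq[N]$, set $\varphi_B=\max_{p\in B}\varphi_p$. This function is continuous, bounded below and satisfies \eqref{strong}. Its minimizing sequences are therefore Cauchy, and it has a unique minimizer $z_B$. We define
\[V(B)=\{p\in[N]\ :\ \varphi_p(z_B)\geq0\}.\]
This is a rule by Proposition \ref{deep}.

Let $R$ be a net for $V$. Among the non-empty subsets of $R$ with at most $D+1$ elements, choose $B$ for which $\lambda=\min\varphi_B$ is largest. Any $D+1$ or fewer of the convex sets $\{\varphi_p\leq\lambda\}$, $p\in R$, have a common point. By Theorem \ref{helly}, they all do. A common point minimizes $\varphi_B$, so it is $z_B$. Taking $p\in R\cap V(B)$, we get $\lambda\geq\varphi_p(z_B)\geq0$. Thus $\varphi_R\geq\varphi_B\geq0$ on all of $Z$.
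\end{proof}

\part{Doubles of free groups}

\section{Construction of the groups}\label{construction}
This section is combinatorial and depends only on $D$. We set $g=2D+6$.

\subsection{Tiles}
For $L\geq1$, let $H$ be the graph with vertices $*,1,\dots,L$ in which $*$ is joined to each other vertex by $|W|$ edges, indexed by $W$. The next lemma is the congruence construction of G. Margulis \cite{Ma}.

\begin{lem}\label{girth}
The graph $H$ has a connected finite cover $\widehat H$ of girth greater than $2g$ and of degree at most $CL^{16g}$, where $C$ depends only on $g$.
\end{lem}
\begin{proof}
A spanning tree gives a basis of $\pi_1(H)$ with $160L$ elements. The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a subgroup of $\SL_2(\Z)$. So we embed $\pi_1(H)$ in $\SL_2(\Z)$ by sending the $j$-th basis element to
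\[\begin{pmatrix}1&2j\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2&1\end{pmatrix}\begin{pmatrix}1&-2j\\0&1\end{pmatrix}.\]
These matrices have entries $O(L^2)$. Hence there is an integer $m=O(L^{4g})$ such that every non-trivial element of length at most $2g$ remains non-trivial modulo $m$. The kernel of reduction modulo $m$ defines a normal cover of degree at most $m^4$. A cycle of length at most $2g$ in this cover would represent a conjugate of such an element, which is impossible.
\end{proof}

Let $U$ be the set of vertices of $\widehat H$ above $*$. We call the other vertices \emph{tiles} and denote their set by $\T$. For a tile $\beta$ and $w\in W$, let $\beta(w)\in U$ be the other end of the edge of index $w$ at $\beta$. Since the girth exceeds $4$, each map $\beta\colon W\to U$ is injective, and the images of two distinct tiles share at most one point. For every $u\in U$ there are exactly $L$ tiles with $\beta(1)=u$.

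As $|U|$ is bounded by a polynomial in $L$, we can fix $L>D+1$ such that
\begin{equation}\label{L}
|U|\,L^{D+1}\left(1-\frac1{D+1}\right)^{L-D-1}\leq\frac14.
\end{equation}

\subsection{Colourings}
A \emph{colouring} is a map $c\colon\T\to[N]$. It is \emph{adapted} to a rule $V$ if, for every $u\in U$, the set
\[R_c(u)=\{c(\beta)\ :\ \beta(1)=u\}\]
is a net for $V$.

\begin{prop}\label{colourings}
For all sufficiently large $N$ there are injective colourings $c_1,\dots,c_M$ such that
\begin{enumerate}[(i)]
\item for every rule $V$ on $[N]$, some $c_i$ is adapted to $V$, and
\item for $i\neq j$, the images of $c_i$ and $c_j$ share at most $g$ colours.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a rule $V$ and let $c$ be a uniformly random colouring. Fix $u\in U$ and a non-empty family of at most $D+1$ of the $L$ tiles with $\beta(1)=u$. Condition on the colours of this family, and let $B$ be the set of these colours. At least $L-D-1$ of the $L$ tiles remain, and their colours are independent and uniform. They all avoid $V(B)$ with probability at most $(1-\frac1{D+1})^{L-D-1}$. There are at most $|U|L^{D+1}$ choices of $u$ and of the family. By \eqref{L}, $c$ fails to be adapted to $V$ with probability at most $1/4$. It fails to be injective with probability at most $|\T|^2/N$, which is at most $1/4$ for large $N$.

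Now take $N^{D+3}$ independent random colourings. The probability that, for some rule, none of them is both injective and adapted is at most
\[2^{N^{D+2}}\cdot2^{-N^{D+3}}.\]
Two independent colourings share $g+1$ colours with probability at most $|\T|^{2g+2}N^{-g-1}$. So the probability that some pair does is at most
\[N^{2D+6}\,|\T|^{2g+2}N^{-g-1}=|\T|^{2g+2}/N.\]
The set $\T$ does not depend on $N$, so both bounds tend to $0$. We choose an outcome avoiding both events and discard the colourings that are not injective.
\end{proof}

We fix such $c_1,\dots,c_M$, with $N\equiv1$ modulo $D+1$.

\subsection{A malnormal subgroup}
Let $F$ be the free group on the letters $a_p,b_p$ for $p\in[N]$ and $e_1,\dots,e_{M-1}$. Let $\mathcal R$ be the rose with these petals.

For each $i$, we define a labelled graph $\Theta_i$ whose vertex set is a copy of $U$. For every tile $\beta$, every $\sigma\in\{a,b\}$ and every $w$ with $w,w\sigma\in W$, it has an edge from $\beta(w)$ to $\beta(w\sigma)$ labelled $\sigma_p$, where $p=c_i(\beta)$. Thus each tile contributes an embedded copy of the tree spanned by $W$, and
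\begin{equation}\label{path}
\text{the word $w_{c_i(\beta)}$ labels a path from $\beta(1)$ to $\beta(w)$ in $\Theta_i$, for all $w\in W$.}
\end{equation}
The graph $\Theta_i$ is connected because $\widehat H$ is.

Let $\Theta$ be obtained from the disjoint union of the $\Theta_i$ by adding, for each $i<M$, one edge labelled $e_i$ from a vertex of $\Theta_i$ to a vertex of $\Theta_{i+1}$. Since the colourings are injective, the labelling is an immersion $\Theta\to\mathcal R$. We choose a base vertex $u_0$ and set $Q=\pi_1(\Theta,u_0)<F$.

\begin{lem}\label{malnormal}
The subgroup $Q$ is malnormal. Moreover, there is a bound on the length of the reduced words that can be read in $\Theta$ starting from two distinct vertices.
\end{lem}
\begin{proof}
Both assertions follow if the complement of the diagonal in the finite graph $\Theta\times_{\mathcal R}\Theta$ is a forest (see \cite[Section 9]{KM} for malnormality). So consider two closed paths in $\Theta$ that read the same non-trivial cyclically reduced word. We must show that they are equal. As $\Theta\to\mathcal R$ is an immersion, it suffices to find a time at which they are at the same vertex.

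This is clear if the word involves a letter $e_i$, since that letter labels only one edge. Otherwise the paths lie in $\Theta_i$ and $\Theta_j$ for some $i,j$. Cut the first path cyclically into maximal subpaths contained in one tile. Since the tiles are trees, there are at least two subpaths and each has distinct endpoints. The successive tiles and cutting points form a closed walk without backtracking in $\widehat H$. By Lemma \ref{girth}, this walk visits more than $g$ tiles. So the word involves more than $g$ colours, and Proposition \ref{colourings}(ii) gives $i=j$. At a time when the colour changes from $p$ to $q$, both paths are at the unique common point of the tiles $c_i^{-1}(p)$ and $c_i^{-1}(q)$.
\end{proof}

\subsection{The square complex}
Let $K$ be obtained from $\Theta\times[0,1]$ and two copies $\mathcal R^0,\mathcal R^1$ of the rose by attaching $\Theta\times\{j\}$ to $\mathcal R^j$ through the labelling. It is a compact square complex with two vertices, and $\Gamma=\pi_1(K)$ is the double $F*_QF$. We call the edges $\{u\}\times[0,1]$ vertical and the petals horizontal.

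For $f\in F$, let $f^0,f^1\in\Gamma$ be its images in the two copies of $F$. The vertical edge over a vertex $u$ of $\Theta$ defines an element $t_u\in\Gamma$, with $t_{u_0}=1$. The squares give the relation
\begin{equation}\label{relation}
f^0\,t_v=t_u\,f^1\qquad\text{whenever $f$ labels a path from $u$ to $v$ in $\Theta$.}
\end{equation}

\begin{prop}\label{complex}
The complex $K$ is non-positively curved, the group $\Gamma$ is torsion-free and hyperbolic, and the elements $t_u$ are pairwise distinct.
\end{prop}
\begin{proof}
Each corner of a square joins a horizontal germ to a vertical one, so the two links are bipartite. They have no double edge because $\Theta\to\mathcal R$ is an immersion. Hence they have girth at least $4$, the universal cover $X$ of $K$ is $\CAT(0)$, and $\Gamma$ is torsion-free. For $u\neq v$, the loop that goes up the vertical edge over $u$ and down the one over $v$ is a local geodesic. So $t_ut_v^{-1}\neq1$.

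By the flat plane theorem \cite[III.H.1.5]{BH}, it remains to show that $X$ contains no flat plane. Such a plane is a union of squares forming a standard grid. A horizontal line of the grid reads a bi-infinite reduced word. The two rows of squares along this line project to two paths in $\Theta$ reading this word. At each vertex of the line the two rows have different vertical edges, so the two paths are at different vertices. This contradicts Lemma \ref{malnormal}.
\end{proof}

\section{Actions in bounded dimension}
Let $\Gamma$ be the group constructed in Section \ref{construction} for $D=2n$.

\begin{theo}\label{noaction}
The group $\Gamma$ has no purely hyperbolic action on an admissible space of dimension at most $n$.
\end{theo}
\begin{proof}
Suppose that $\Gamma$ has such an action on $Y$. The embeddings $f\mapsto f^0$ and $f\mapsto f^1$ give two purely hyperbolic actions of $F$, so Section \ref{central} applies. Let $z=(x^0,x^1)\in Y\times Y$ be the central point and let $V$ be the rule of Proposition \ref{rule}. By Proposition \ref{colourings}, some $c_i$ is adapted to $V$.

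For a vertex $v$ of $\Theta_i$, set
\[\delta(v)=d(x^0,t_vx^1).\]
Let $u$ be a vertex of $\Theta_i$ where this function takes its maximum $\delta$. If $\delta=0$, then $t_ut_v^{-1}$ fixes $x^0$ for every vertex $v$ of $\Theta_i$. This is impossible, because the action is free and $t_u\neq t_v$ for $v\neq u$. So $\delta>0$.

Set $x=x^0$ and $y=t_ux^1$, and consider the point
\[z'=(t_ux^1,\,t_u^{-1}x^0)\in Y\times Y.\]
We have $d(x,y)=\delta$ and $d(z,z')^2=2\delta^2$. Let $p\in R_{c_i}(u)$, and let $\beta$ be the tile with $\beta(1)=u$ and $c_i(\beta)=p$. We define two free actions of $F_2$ on $Y$ by
\[\rho(w)=w_p^0,\qquad\rho'(w)=t_u\,w_p^1\,t_u^{-1}.\]
For $w\in W$ and $v=\beta(w)$, relations \eqref{path} and \eqref{relation} give $t_uw_p^1=w_p^0t_v$. Hence
\[d(\rho(w)x,\rho'(w)y)=d(w_p^0x^0,w_p^0t_vx^1)=\delta(v)\leq\delta.\]
So Proposition \ref{strict} applies. By \eqref{phi}, it yields
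\begin{align*}
\varphi_p(z')&=\sum_{w\in W}\left(d(y,\rho(w)x)^2+d(x,\rho'(w)y)^2-d(x,\rho(w)x)^2-d(y,\rho'(w)y)^2\right)\\
&<2|W|\,\delta^2=|W|\,d(z,z')^2.
\end{align*}
Let $(z_s)$ be the geodesic from $z$ to $z'$. By \eqref{strong},
\[\varphi_p(z_s)\leq s\left(\varphi_p(z')-(1-s)|W|\,d(z,z')^2\right).\]
For small $s>0$, the right-hand side is negative for all $p$ in the finite set $R_{c_i}(u)$. This set is a net for $V$, which contradicts Proposition \ref{rule}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The subgroup $Q$ is malnormal by Lemma \ref{malnormal}, and (i) is Proposition \ref{complex}. Complete $\CAT(-1)$ spaces are admissible, so (ii) follows from Theorem \ref{noaction}. If $\Gamma$ acts geometrically on a proper $\CAT(0)$ space $Y$, then $Y$ is Gromov hyperbolic and the action is purely hyperbolic. If moreover $Y$ has no flat triangle, then it is admissible, and Theorem \ref{noaction} gives $\dim Y>n$. This proves (iii).
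\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Let $\Gamma$ be given by Theorem \ref{main}. A geodesic space with a geometric action is proper, hence complete. So the $\CAT(-1)$ dimension of $\Gamma$ exceeds $n$ by (ii). Its $\CAT(0)$ dimension is at most $2$ by (i). It is at least $2$ by (iii), since a space containing a flat triangle has dimension at least $2$.
\end{proof}

\end{document}
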